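\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{{\bf u}}
\newcommand{\be}{{\bf e}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bP}{{\bf P}}
\newcommand{\bL}{{\bf L}}
\newcommand{\bphi}{\boldsymbol\phi}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Finite-time pinch-off]{Finite-time pinch-off for Stokes jets with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

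\begin{abstract}
We consider a periodic column of viscous liquid in three dimensions, governed by the Stokes equations and driven only by surface tension. Experiments and one-dimensional models indicate that such a column breaks in finite time. We prove that this happens for the full free boundary problem: there are smooth axisymmetric solutions whose radius tends to zero in finite time, at exactly one point per period. The neck is asymptotically self-similar, and both Papageorgiou's profile and the flatter profiles of Brenner, Lister, and Stone occur. The proof rests on derivative estimates of high order for the Stokes system in a thin neck, localized at the scale of its radius. We also obtain the sharp blow-up rates of the velocity and the stress.
\end{abstract}

\maketitle

\section{Introduction}

Let $h=h(z,t)$ be positive and $\ell$-periodic in $z$, and let
$$\Omega(t)=\{(x',z)\in\R^2\times\R:\ |x'|<h(z,t)\}$$
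be occupied by a viscous incompressible liquid, with free surface $\Gamma(t)=\partial\Omega(t)$. When inertia and the surrounding gas are neglected, the motion is described by
\begin{equation}\label{main}
\begin{cases}
\mu\Delta\bu=\nabla p,\quad \nabla\cdot\bu=0&\text{in }\Omega(t),\\
\mathbb T{\bf n}=-\gamma\mathcal K{\bf n}&\text{on }\Gamma(t),\\
\partial_th+u^z\partial_zh=u^r&\text{on }\Gamma(t).
\end{cases}
\end{equation}
Here $\mu,\gamma>0$, $\mathbb T=2\mu\sym\nabla\bu-p\mathbb I$ is the Cauchy stress, ${\bf n}$ is the outer unit normal, and $\mathcal K$ is the sum of the principal curvatures, equal to $1/h$ on a cylinder. The velocity $\bu=u^r\be_r+u^z\be_z$ and the pressure are axisymmetric and $\ell$-periodic. The period is fixed and there is no external force. By rescaling time, velocity, and pressure, we assume that $\mu=1$ and $\gamma=6$.

The capillary instability of a viscous column goes back to Rayleigh \cite{Ray}. Its last stage, in which a neck pinches off, has been studied mainly through slender-jet models; see \cite{E97,EF}. For the one-dimensional model of \eqref{main}, Renardy \cite{R94,R01} proved breakup in finite time. Papageorgiou \cite{Pa} found a self-similar solution of that model with minimal radius about $0.0709(\gamma/\mu)(T-t)$ and axial length of order $(T-t)^{\beta}$, $\beta\approx0.175$. Brenner, Lister, and Stone \cite{BLS} found a countable family of further profiles, and Eggers \cite{E12} studied their linear stability. The breakup has also been examined in computations \cite{Po} and experiments \cite{MT}.

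Much less is known for the full equations. For the local theory of Stokes flow driven by surface tension, see G\"unther and Prokert \cite{GP}. C\'ordoba, C\'ordoba, Fefferman, and Fontelos \cite{CCFF} ruled out the uniform collapse of a whole segment of a viscous jet. The splash singularities of \cite{CCFGG,CS} are of another type, since there the gas between two parts of the liquid is pinched. We are not aware of an earlier proof that a smooth solution of \eqref{main} can pinch off. The difficulty is that the slender-jet approximation drops the terms with the most derivatives, and it has to be justified up to the time at which the domain degenerates. In this paper we prove pinch-off for \eqref{main}.

Our starting point is the work of Dong, Li, Teng, and Zhang \cite{DLTZ} on Stokes flow between nearly touching rigid inclusions, which builds on \cite{LX}. They split the solution into pieces multiplied by free constants, and subtract from each piece explicit divergence-free fields, polynomial across the gap, with matching pressures. An energy iteration then bounds the remainder at the scale of the local gap. As a result, each derivative along the neck costs only the inverse of its length, and not of its width. We apply this idea to a neck of liquid. The free constant is now the tension of the jet, and the auxiliary field is a uniaxial extension. Since the neck is an unknown, the estimates must not lose derivatives. We therefore carry out the localization with slowly varying weights, and replace the higher correctors of \cite{DLTZ} by differentiation in a coordinate in which the problem is translation invariant.

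For the evolution we follow a scheme familiar from other blow-up problems: stretching damps the high derivatives, and finitely many unstable modes are removed by a topological argument. See Merle and Zaag \cite{MZ} and Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS}.

To state the results, we describe the profiles in their known Lagrangian form \cite{E97,EF}. For an integer $n\ge1$ and $\beta\in[0,1]$, put
\begin{equation}\label{par}
\delta=2+\beta,\qquad q=2n\delta,\qquad a=\frac1{q-2},\qquad b=a(a+1).
\end{equation}
Define the smooth even function $\chi\ge a$ by
\begin{equation}\label{chi}
(\chi-a)(\chi+a+1)^{q-1}=\xi^{2n},\qquad \xi\in\R.
\end{equation}
We call $\beta\in(0,1)$ \emph{admissible} for $n$ if
\begin{equation}\label{adm}
\int_\R(\chi-b)\chi^{-4}\,d\xi=0 .
\end{equation}
By Lemma \ref{lem:beta}, an admissible $\beta$ exists for every $n$. The Eulerian profile $\Phi$ is given by
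$$\Phi\Big(\int_0^\xi\chi^{-2}\Big)=\chi(\xi).$$
It satisfies $\min\Phi=\Phi(0)=a$ and $\Phi(x)\sim(\beta|x|/\delta)^{1/\beta}$ as $|x|\to\infty$. The case $n=1$ is that of \cite{Pa}, and $n\ge2$ is that of \cite{BLS}. Throughout, $\tau=T-t$, and $f_1\asymp f_2$ means that $f_1/f_2$ lies between two positive constants.

\subsection{Pinch-off and the Shape of the Neck}
In the following, $\varepsilon$ measures the aspect ratio of the initial jet.

\begin{theorem}\label{thm1}
Let $n\ge1$ and let $\beta$ be admissible for $n$. There exist $\nu,c,C>0$ with the following property. For all sufficiently small $\varepsilon,T>0$, there are a period $\ell\asymp\varepsilon^{-1}$ and a $C^\infty$ solution of \eqref{main} on $[0,T)$, with $h$ even in $z$, such that

(i) for $|z|\le\ell/2$,
$$c\big(\tau+|\varepsilon z|^{1/\beta}\big)\le h(z,t)\le C\big(\tau+|\varepsilon z|^{1/\beta}\big);$$

(ii) for $|\varepsilon z|\le c$,
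$$\Big|h(z,t)-\tau\,\Phi\Big(\frac{\varepsilon z}{\tau^\beta}\Big)\Big|\le Ch(z,t)^{1+\nu}.$$
In particular, $\min_zh(z,t)=a\tau+O(\tau^{1+\nu})$, and the jet pinches off at time $T$ exactly at the points $z\in\ell\mathbb Z$.
\end{theorem}

\begin{remark}
In physical units the minimal radius is asymptotic to $(a/6)(\gamma/\mu)(T-t)$. For $n=1$, the numerical root $\beta\approx0.175$ of \eqref{adm} gives $a/6\approx0.0709$. We use neither this value nor uniqueness of the root. Since $a\to0$ as $n\to\infty$, infinitely many thinning speeds occur.
\end{remark}

\subsection{Blow-up Rates of the Velocity and the Stress}
Let $v(z,t)$ denote the mean of $u^z$ over the cross-section at height $z$.

\begin{theorem}\label{thm2}
The solutions of Theorem \ref{thm1} satisfy
$$|\nabla\bu|+|p|\le\frac{C}{\tau+|\varepsilon z|^{1/\beta}}\qquad\text{in }\Omega(t)\cap\{|z|\le\ell/2\},$$
and $\partial_zv(0,t)=(2+O(\tau^\nu))/\tau$. Moreover,
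$$\|\mathbb T\|_{L^\infty(\Omega(t))}\asymp\tau^{-1},\qquad \|\bu\|_{L^\infty(\Omega(t))}\asymp\varepsilon^{-1}\tau^{\beta-1}.$$
\end{theorem}

\begin{remark}
The initial data are selected from an explicit finite-dimensional family, and we do not prove that the pinch-off is stable. Nor do we treat the Navier--Stokes equations, for which inertia is expected to lead to a different profile \cite{E97}.
\end{remark}

In Section \ref{sec2} we estimate the Stokes system in a slender jet and reduce \eqref{main} to one equation for the radius. Section \ref{sec3} introduces the approximate solution and the bootstrap hypotheses. The higher derivatives are estimated in Section \ref{sec4}, and the tension and the profile in Section \ref{sec5}. Both theorems are proved in Section \ref{sec6}.

\section{Preliminary results}\label{sec2}

\subsection{The Stokes system in a slender jet}
Fix a positive $\ell$-periodic function $h$. We consider fields $\bphi=\phi^r\be_r+\phi^z\be_z$ that are axisymmetric and have periodic gradient. For such a field, the increment $[\bphi]$ of $\phi^z$ over one period is a constant. Given $F\in\R$, we seek $\bu$ in this class and a periodic $p$ with
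\begin{equation}\label{weak}
\nabla\cdot\bu=0,\qquad \int_\Omega\mathbb T:\nabla\bphi+6\int_\Gamma\operatorname{div}_\Gamma\bphi=6\pi F[\bphi]\quad\text{for all }\bphi,
\end{equation}
where the integrals are over one period. The number $6\pi F$ is the tension of the jet.

For periodic $\bphi$ we have $\int_\Gamma\operatorname{div}_\Gamma\bphi=\int_\Gamma\mathcal K\bphi\cdot{\bf n}$, and symmetric test fields suffice by averaging over $O(2)$. Thus a solution of \eqref{weak} satisfies the first two lines of \eqref{main}. It is smooth if $h$ is smooth \cite{ADN}, and it is periodic if $[\bu]=0$.

Introduce the coordinate $y$ and the slope $\theta$ by
\begin{equation}\label{y}
dy=dz/h,\qquad \theta=\partial_zh=\partial_y\ln h,
\end{equation}
and let $Y$ be the period in $y$. We write $\|\cdot\|_k$ for the norm of $H^k(\R/Y\mathbb Z)$ with the measure $dy$. Uniformly in $Y\ge1$, the space $H^{3/2}$ is an algebra embedded in $L^\infty$, and functions in $W^{2,\infty}$ are multipliers on it. A smooth periodic weight $\omega(y)>0$ is called \emph{$\eta$-slow} if $\|\partial_y\ln\omega\|_{W^{2,\infty}}\le\eta$.

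\begin{prop}\label{prop:AB}
There is $c_*>0$ such that, for every $Y\ge1$, there are analytic maps $A,B$ from $\{\|\theta\|_{3/2}<c_*\}$ to $H^{3/2}$ with the following properties. They commute with translations, vanish at $\theta=0$, and satisfy $|A|,|B|\le1/2$. All constants below are independent of $Y$.

(i) If $\theta$ is given by \eqref{y}, then \eqref{weak} has a solution, unique up to adding a constant multiple of $\be_z$, and
\begin{equation}\label{normal}
\big(u^r-\theta(u^z-v)\big)\big|_\Gamma=-\frac h2\,\partial_zv=1+A[\theta]-\frac Fh\big(1+B[\theta]\big).
\end{equation}

(ii) If $\omega_1,\dots,\omega_k$ are $(c_*/k)$-slow, then the $k$-th Fr\'echet derivative satisfies
$$\big\|\omega_1\cdots\omega_k\,A^{(k)}[\theta](\theta_1,\dots,\theta_k)\big\|_{3/2}\le C(k)\prod_{i=1}^k\|\omega_i\theta_i\|_{3/2}.$$
If $\omega$ is $\eta$-slow with $\eta\le c_*$, then
$$\big\|\omega A'[\theta](\omega^{-1}\theta_1)-A'[0]\theta_1\big\|_{3/2}\le C(\eta+\|\theta\|_{3/2})\|\theta_1\|_{3/2}.$$
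The same estimates hold for $B$.

(iii) The operator $A'[0]\partial_y$ is a Fourier multiplier whose symbol at frequency $k$ has real part at most $C-c|k|$. The symbol of $B'[0]\partial_y$ is bounded by $C(1+|k|)^{1/2}$.
\end{prop}

\begin{proof}
{\bf Step I. Rescaling.}
We write the solution as $(\bu_0,p_0)+F(\bu_1,p_1)$. The pair with index $j=0$ solves \eqref{weak} with $F=0$. The pair with $j=1$ solves it with $F=1$ and without the surface integral. Let $X=x'/h$, which ranges over the unit disk $\mathbb D$, and let $r=|X|$. Put
$$\bu_j=v_j(z)\be_z+h^{-j}U(X,y),\qquad \partial_zv_j=h^{-1-j}\alpha(y),\qquad p_j=h^{-1-j}\Pi(X,y),$$
where $v_j$ is the sectional mean of $u_j^z$. Then $\nabla\bu_j=h^{-1-j}G^j_\theta Z$, where $Z=(U,\alpha,\Pi)$ and
$$G^j_\theta Z=\nabla_{X,y}U+\alpha\,\be_z\otimes\be_z-\theta\,(X\cdot\nabla_XU+jU)\otimes\be_z .$$

Let $\cU$ be the space of axisymmetric, swirl-free, $Y$-periodic triples $Z\in H^1\times L^2\times L^2$, with $\alpha=\alpha(y)$, such that $U^z$ has zero mean on each section. We scale the test field in the same way, with exponent $1-j$ in place of $j$. Since $dx'dz=h^3dXdy$, all powers of $h$ cancel. The problem becomes $\cL_\theta Z=\mathcal R_\theta$ in $\cU^*$, where
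$$(\cL_\theta Z)(\hat Z)=\iint\Big\{(2\sym G^j_\theta Z-\Pi\,\mathbb I):G^{1-j}_\theta\hat Z-\hat\Pi\tr G^j_\theta Z\Big\}\,dXdy .$$
For $j=1$ we have $\mathcal R_\theta(\hat Z)=6\pi\int\hat\alpha\,dy$. For $j=0$, with $\langle\theta\rangle=(1+\theta^2)^{1/2}$,
$$\mathcal R_\theta(\hat Z)=-12\pi\int\Big\{\langle\theta\rangle\hat U^r+\frac{\theta\be_r+\be_z}{\langle\theta\rangle}\cdot\big(\hat\alpha\be_z+\partial_y\hat U-\theta\hat U\big)\Big\}\Big|_{r=1}dy .$$
Averaging the equation $\tr G^j_\theta Z=0$ over $\mathbb D$ gives
\begin{equation}\label{alpha}
\alpha=-2(U^r-\theta U^z)|_{r=1}.
\end{equation}

{\bf Step II. The straight cylinder.}
We claim that $\cL_0:\cU\to\cU^*$ is invertible, uniformly in $Y$. Cut the cylinder into cells of length between $1$ and $2$. On a cell, the field $U+(\int^y\alpha)\be_z$ has gradient $G_0^jZ$, whose mean is a diagonal matrix by symmetry. Korn's inequality gives $\|G_0^jZ\|_{L^2}\le C\|\sym G_0^jZ\|_{L^2}$. Now $\alpha$ is the sectional mean of the $zz$-entry of $G_0^jZ$, and $U$ has zero sectional mean. Hence
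$$\|U\|_{H^1}+\|\alpha\|_{L^2}\le C\|\sym G_0^jZ\|_{L^2}.$$

Next, given $\Pi$, let $\hat\alpha$ be its sectional mean. On each cell, solve $\nabla\cdot\hat U=\Pi-\hat\alpha$ in $H^1_0$ by Bogovskii's operator, and average over $O(2)$. The sectional mean of $\hat U^z$ has zero derivative and vanishes at the ends of the cell, so it is zero. Thus $\tr G_0^j\hat Z=\Pi$ and $\|\hat U\|_{H^1}+\|\hat\alpha\|_{L^2}\le C\|\Pi\|_{L^2}$. Coercivity and this inf-sup condition prove the claim.

Since $\cL_0$ commutes with translations, it is also an isomorphism from $\cU_1=\{Z\in\cU:\partial_yZ\in\cU\}$ onto $\mathcal F=\{S\in\cU^*:\partial_yS\in\cU^*\}$.

{\bf Step III. The auxiliary solution and the remainder.}
For $\theta=0$, direct substitution shows that the solution is the uniaxial flow
$$Z_*=((X,0),-2,8)\quad(j=0),\qquad Z_*=((-X,0),2,-2)\quad(j=1).$$
The remainder $\tilde Z=Z-Z_*$ solves
$$\cL_\theta\tilde Z=S_\theta:=(\mathcal R_\theta-\mathcal R_0)-(\cL_\theta-\cL_0)Z_* .$$
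Here $S_\theta(\hat Z)$ is a finite sum of terms $\int c(\theta)\,l(\hat Z)\,dy$, where $c$ is analytic, $c(0)=0$, and $l$ is of one of two types:
\begin{itemize}
\item[(a)] $l(\hat Z)$ is the trace of $\hat U^r$ or $\hat U^z$ at $r=1$, or the integral over $\mathbb D$ of a component of $(\hat U,\nabla\hat U,\hat\alpha,\hat\Pi)$ against a polynomial in $X$. Then $l:\cU\to L^2$ is bounded.
\item[(b)] $l(\hat Z)$ is the $y$-derivative of one of these traces. Then $l:\cU\to H^{-1/2}$ is bounded.
\end{itemize}
It follows that $\theta\mapsto S_\theta$ is analytic from a ball of $H^{3/2}$ to $\mathcal F$. The operator $\cL_\theta-\cL_0:\cU_1\to\mathcal F$ is a quadratic polynomial in $\theta$. Its norm is $O(\|\theta\|_1)$, because $H^1_y$ acts by multiplication on $H^1_yL^2_X$. So for small $c_*$ there is a unique solution $\tilde Z[\theta]\in\cU_1$, analytic in $\theta$, of size $O(\|\theta\|_{3/2})$.

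The trace maps $\cU_1$ to $H^{3/2}$. We define $A$ (for $j=0$) and $-B$ (for $j=1$) to be $(\tilde U^r-\theta\tilde U^z)|_{r=1}$. Then (i) follows from \eqref{alpha}.

{\bf Step IV. Localization.}
Multiplication by $\omega(y)$ preserves $\cU$ and $\cU_1$, since the constraint on $U^z$ is imposed section by section. It acts on $\mathcal F$ by duality. We have
$$G^j_\theta(\omega^{\pm1}Z)=\omega^{\pm1}\big(G^j_\theta Z\pm(\partial_y\ln\omega)U\otimes\be_z\big).$$
Hence, if $\omega$ is $\eta$-slow,
\begin{equation}\label{conj}
\|\omega\cL_\theta\omega^{-1}-\cL_0\|_{\cU_1\to\mathcal F}\le C(\eta+\|\theta\|_{3/2}).
\end{equation}
After decreasing $c_*$, the operator $\omega\cL_\theta\omega^{-1}$ has a uniformly bounded inverse for $\eta\le c_*$. Differentiating the equation for $\tilde Z$ gives
\begin{equation}\label{diffZ}
\cL_\theta\tilde Z^{(k)}(\theta_1,\dots,\theta_k)=S_\theta^{(k)}(\theta_1,\dots,\theta_k)-\sum_{\emptyset\ne I\subset\{1,\dots,k\}}\cL^{(|I|)}_\theta(\theta_I)\,\tilde Z^{(k-|I|)}(\theta_{I^c}).
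\end{equation}
Multiply by $\omega_1\cdots\omega_k$. The $\theta_i$ enter the derivatives of $S_\theta$ and $\cL_\theta$ through pointwise products, so each $\omega_i$ can be attached to its $\theta_i$. This only creates factors $\partial_y\ln\omega_i$. Every partial product of the $\omega_i$ is $c_*$-slow. Induction on $k$ gives the first estimate of (ii) for $\tilde Z$ in $\cU_1$, and hence for $A$ and $B$.

For $k=1$, apply \eqref{diffZ} to $\omega^{-1}\theta_1$ and multiply by $\omega$. The right-hand side differs from $S_0'\theta_1$ by $O((\eta+\|\theta\|_{3/2})\|\theta_1\|_{3/2})$ in $\mathcal F$. Together with \eqref{conj}, this gives the second estimate.

{\bf Step V. The symbols.}
Both $A'[0]\theta$ and $-B'[0]\theta$ are given by the trace of the radial velocity of $\cL_0^{-1}S_0'\theta$. The terms of type (a) contribute a translation invariant operator from $L^2$ to $H^{1/2}$, whose symbol is therefore $O((1+|k|)^{-1/2})$. Terms of type (b) occur only for $j=0$, and their linear part is $12\pi\int\partial_y\theta\,\hat U^r|_{r=1}dy$. They contribute $12\pi N\partial_y\theta$, where $Nf$ is the radial surface velocity produced by the load $\int f\hat U^r|_{r=1}dy$.

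By the variational principle, $N$ is a nonnegative symmetric multiplier, and
$$\int fNf\,dy\ge2\int f\phi^r|_{r=1}\,dy-2\iint|\sym\nabla\bphi|^2$$
for every periodic, axisymmetric, swirl-free and divergence-free $\bphi$ on the cylinder. For a frequency $k\ge1$, take $f=\cos ky$ and
$$\bphi=r^{-1}(\partial_y\psi\,\be_r-\partial_r\psi\,\be_z),\qquad \psi=k^{-1}\psi_0(k(1-r))\sin ky,$$
where $\psi_0$ is smooth, $\psi_0(0)=1$, and $\psi_0=0$ on $[1/2,\infty)$. Then $\phi^r|_{r=1}=f$ and $\iint|\nabla\bphi|^2\le CkY$. Optimizing over multiples of $\bphi$, we find that the symbol of $N$ is at least $c/k$. This proves (iii).
\end{proof}

We use the pairing
$$\langle Q_1,Q_2\rangle=\int(Q_1Q_2+\partial_y^2Q_1\,\partial_y^2Q_2)\,dy,\qquad |\langle Q_1,Q_2\rangle|\le C\|Q_1\|_{5/2}\|Q_2\|_{3/2}.$$

\begin{lemma}\label{lem:G}
For each $C_1>0$ there is $c_1\in(0,c_*)$ with the following property. Suppose that $\rho:=F/h\in(0,C_1)$, $\|\theta\|_{3/2}<c_1$, and $\omega$ is $c_1$-slow. Then
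$$\cN_\omega Q:=\omega\big(A'[\theta]-\rho B'[\theta]\big)\partial_y(\omega^{-1}Q)$$
satisfies, with constants depending only on $C_1$,
$$\|\cN_\omega Q\|_{3/2}\le C\|Q\|_{5/2},\qquad \langle Q,\cN_\omega Q\rangle\le-c\|Q\|_{5/2}^2+C\|Q\|_2^2 .$$
\end{lemma}

\begin{proof}
Since $\rho$ is bounded and $\partial_y\rho=-\theta\rho$ is bounded in $H^1$, multiplication by $\rho$ is bounded on $H^1$ and $H^2$, hence on $H^{3/2}$. By Proposition \ref{prop:AB} (ii),
$$\|\cN_\omega Q-A'[0]\partial_yQ+\rho B'[0]\partial_yQ\|_{3/2}\le Cc_1\|Q\|_{5/2}.$$
By (iii), $\|\rho B'[0]\partial_yQ\|_{3/2}\le C\|Q\|_2$ and $\langle Q,A'[0]\partial_yQ\rangle\le-c\|Q\|_{5/2}^2+C\|Q\|_2^2$. Take $c_1$ small and use Young's inequality.
\end{proof}

\subsection{The evolution in mass coordinates}
Let $0<\varepsilon\le1$ and $\mathbb S=\R/4\mathbb Z$. A function $g$ of $s\in\mathbb S$ defines a periodic jet by
\begin{equation}\label{mass}
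h=e^g,\qquad z=\varepsilon^{-1}\int_0^sh^{-2}\,ds,\qquad\text{so that}\quad\partial_y=\varepsilon h^3\partial_s,\quad\theta=\partial_yg .
\end{equation}
From now on, a dot or $\partial_t$ denotes the time derivative at fixed $s$. We consider the equation
\begin{equation}\label{evol}
\dot h=1-\frac Fh+E,\qquad E=A[\theta]-\frac FhB[\theta],\qquad F=\frac{\int_{\mathbb S}h^{-3}(1+A)\,ds}{\int_{\mathbb S}h^{-4}(1+B)\,ds}.
\end{equation}
Dropping $A$ and $B$ gives the one-dimensional model mentioned in the introduction.

Every smooth solution of \eqref{evol} gives an exact solution of \eqref{main}. Indeed, the choice of $F$ says that
\begin{equation}\label{constraint}
\int_{\mathbb S}h^{-3}\dot h\,ds=0,
\end{equation}
so the period $\ell=\varepsilon^{-1}\int_{\mathbb S}h^{-2}ds$ is constant. Take the solution of \eqref{weak} with $v(0)=0$. By \eqref{normal},
\begin{equation}\label{v}
v=-2\varepsilon^{-1}\int_0^sh^{-3}\dot h\,ds=\dot z .
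\end{equation}
Thus $[\bu]=0$. The time derivative of $h$ at fixed $z$ is $\dot h-v\theta$, which equals $u^r-\theta u^z$ on $\Gamma$ by \eqref{normal}. This is the last line of \eqref{main}.

Given $C_1$, let $\mathcal O$ be the open set of $g\in H^{5/2}(\mathbb S)$ such that $Y>1$, $\|\theta\|_{3/2}<c_1$, and $F/h<C_1$.

\begin{prop}\label{prop:lwp}
For smooth initial data in $\mathcal O$, \eqref{evol} has a local smooth solution, which can be continued as long as $g$ stays in a compact subset of $\mathcal O$. It is even if the data are even. For a smooth finite-dimensional family of smooth data, it depends continuously on the parameter in every $C^k$ norm, on compact intervals of existence.
\end{prop}

\begin{proof}
Write \eqref{evol} as $\dot g=\mathcal G(g)$. We use the following result \cite[Sections 8.1--8.3]{Lu}. Suppose that $\mathcal G:\mathcal O\to H^{3/2}$ is analytic and that each $\mathcal G'(g)$ generates an analytic semigroup on $H^{3/2}$ with domain $H^{5/2}$. Then the equation defines a local semiflow on $\mathcal O$, the time of existence is locally uniform, and the solution in $C_tH^{5/2}\cap C^1_tH^{3/2}$ depends smoothly on the data.

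Written in the variable $s$, the problem $\cL_\theta Z=\mathcal R_\theta$ is posed in fixed spaces. Its coefficients depend analytically on the pair $(\theta,\varepsilon h^3)\in H^{3/2}(\mathbb S)^2$. Hence $A$ and $B$ are analytic functions of this pair, and $\mathcal G$ is analytic. A variation $Q$ of $g$ changes the pair by $(\partial_yQ+3\theta Q,\,3\varepsilon h^3Q)$, and the variation of $F$ contributes an operator of rank one. Therefore
$$\mathcal G'(g)=h^{-1}\cN_1+\mathcal C,\qquad \mathcal C:H^{5/2}\to H^{3/2}\text{ compact}.$$
In particular, $\|\mathcal CQ\|_{3/2}\le\eta\|Q\|_{5/2}+C(\eta)\|Q\|_2$ for every $\eta>0$. Give $H^2$ the inner product $\langle\cdot,\cdot\rangle_h$ obtained by replacing $dy$ with $h\,dy$. By the identity
\begin{equation}\label{hid}
h\,\partial_y^2(h^{-1}f)=\partial_y^2f-2\theta\,\partial_yf+(\theta^2-\partial_y\theta)f
\end{equation}
and Lemma \ref{lem:G}, we have $\langle Q,\mathcal G'(g)Q\rangle_h\le-c\|Q\|_{5/2}^2+C(g)\|Q\|_2^2$. With this pivot space, $H^{3/2}$ is the dual of $H^{5/2}$. The generation property follows from Lions' theorem on coercive forms.

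Finally, $\mathcal G$ commutes with translations and with reflection in $s$. Reflection gives evenness. Smooth dependence on translates of the data gives smoothness in $s$ and the stated continuity; this is Angenent's parameter trick \cite{An}. Smoothness in $t$ then follows from the equation.
\end{proof}

\section{The approximate solution}\label{sec3}

\subsection{The profiles}
With the parameters \eqref{par}, let
$$\cP(h,\tau)=(h-a\tau)(h+(a+1)\tau)^{q-1},\qquad \cP_1=\cP(\cdot,1).$$
Since $(q-1)a=a+1$, we have
\begin{equation}\label{dP}
\partial_h\cP=qh\,(h+(a+1)\tau)^{q-2},\qquad \partial_\tau\cP=q(h-b\tau)(h+(a+1)\tau)^{q-2}.
\end{equation}
Thus $\cP_1$ is increasing on $(0,\infty)$, and $\chi=\cP_1^{-1}(\xi^{2n})$ is smooth. Also $\chi\asymp(1+|\xi|)^{1/\delta}$ uniformly in $\beta\in[0,1]$, and $\chi\sim|\xi|^{1/\delta}$ at infinity.

\begin{lemma}\label{lem:beta}
For each $n\ge1$ there is an admissible $\beta\in(0,1)$.
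\end{lemma}

\begin{proof}
The integral in \eqref{adm} is continuous in $\beta\in[0,1)$, and it tends to $+\infty$ as $\beta\to1$. Differentiating \eqref{chi} gives $\delta\xi\chi\chi'=\chi^2+\chi-b$. For $\beta=0$, the integrand therefore equals $-(\xi\chi^{-2})'$, and the integral is $-2$.
\end{proof}

Fix $n$ and an admissible $\beta$, and put $\kappa=(1-\beta)/4$. We identify $\mathbb S$ with $[-2,2]$. Fix a smooth even function $\Sigma$ on $\mathbb S$ with $\Sigma=s^{2n}$ for $|s|\le1$ and $\Sigma\ge1$ elsewhere. For $0<\tau\le1$, define $H\ge a\tau$, $R$, and $D$ by
$$\cP(H,\tau)=\Sigma(s),\qquad R=H+2\tau,\qquad D=R^\delta\partial_s .$$
Then $H=\tau\chi(s/\tau^\delta)$ for $|s|\le1$. By \eqref{dP},
\begin{equation}\label{HR}
H\asymp R\asymp\tau+|s|^{1/\delta},\qquad \dot H=1-\frac{b\tau}H,\qquad \dot R=-1-\frac{b\tau}H .
\end{equation}
By the implicit function theorem, $H$ is smooth up to $\tau=0$ away from $(s,\tau)=(0,0)$. Scaling then gives $|\partial_s^kH|\le C(k)R^{1-\delta k}$. Hence
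\begin{equation}\label{DH}
|D^k\ln H|+|D^k\ln R|+|D^k(\tau/H)|\le C(k),\qquad k\ge1 .
\end{equation}

\subsection{The linearized model}
Let $h$ be an even solution of \eqref{evol}. We measure its distance from $H$ by
$$w=\ln(h/H),\qquad \Psi=\cP(h,\tau)-\Sigma,\qquad f=F/\tau-b .$$
By \eqref{dP},
\begin{equation}\label{Psi}
\dot\Psi=q\,(h+(a+1)\tau)^{q-2}(hE-\tau f).
\end{equation}
Fix an even $\zeta\in C_c^\infty(-1,1)$ with $\zeta=1$ on $[-\frac12,\frac12]$, and set
$$\sigma=-\ln\tau,\qquad\xi=s/\tau^\delta,\qquad\tilde\chi=h/\tau,\qquad\varphi(\xi,\sigma)=\tau^{-q}\zeta(s)\Psi .$$
We extend $\varphi$ by zero to $\xi\in\R$. Then \eqref{Psi} becomes
\begin{equation}\label{phi}
\partial_\sigma\varphi+\delta\xi\partial_\xi\varphi-q\varphi=q\,\zeta\,(\tilde\chi+a+1)^{q-2}(\tilde\chi E-f).
\end{equation}

Let $\cX$ be the Banach space of even functions
$$\varphi=\sum_{i=0}^n\varphi_i\xi^{2i}+|\xi|^{2n+\kappa/\delta}\varphi_*(|\xi|),\qquad\|\varphi\|_\cX=\sum_i|\varphi_i|+\sup|\varphi_*|,$$
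where $\varphi_i\in\R$, and $\varphi_*$ is continuous on $(0,\infty)$ and tends to zero at both ends. Even functions in $C_c^\infty(\R)$ are dense in $\cX$. For even $\varphi$ we have
\begin{equation}\label{X}
|\varphi|\le C\|\varphi\|_\cX\,\chi^{q+\kappa},\qquad \|\varphi\|_\cX\le C\|\varphi\|_{C^{2n+1}[-1,1]}+C\sup_{|\xi|\ge1}\chi^{-q}|\varphi| .
\end{equation}
With $J(x)=(x-b)x^{-4}$, define
$$\Lambda(\varphi)=\Big(\int_\R\chi^{-4}d\xi\Big)^{-1}\int_\R\frac{J'(\chi)}{\cP_1'(\chi)}\,\varphi\,d\xi,\qquad
\bL\varphi=q\varphi-\delta\xi\partial_\xi\varphi-q(\chi+a+1)^{q-2}\Lambda(\varphi).$$
The integrand in $\Lambda$ is $O(\|\varphi\|_\cX\chi^{\kappa-3})$, and $3-\delta=4\kappa$. So $\Lambda$ is bounded on $\cX$.

\begin{lemma}\label{lem:spec}
The operator $\bL$ generates a $C_0$ semigroup on $\cX$. There exist $\nu\in(0,\kappa/2)$, $\nu_0>0$, a projection $\bP$ of finite rank commuting with the semigroup, and a Euclidean norm $|\cdot|$ on its range, such that
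$$\|e^{\sigma\bL}(I-\bP)\|\le C_2e^{-(\nu+\nu_0)\sigma}\quad(\sigma\ge0),\qquad \bx\cdot(\bL+\nu)\bx\ge\nu_0|\bx|^2\quad(\bx\in\operatorname{Ran}\bP).$$
\end{lemma}

\begin{proof}
The operator $q-\delta\xi\partial_\xi$ generates the semigroup $\varphi\mapsto e^{q\sigma}\varphi(e^{-\delta\sigma}\cdot)$. It preserves the polynomial part of $\cX$ and has norm $e^{-\kappa\sigma}$ on the other part. So its essential growth bound is at most $-\kappa$. A compact perturbation of the generator does not change this bound \cite[Proposition IV.2.12]{EN}.

By \cite[Theorem V.3.1]{EN}, the spectrum of $\bL$ with real part at least $-\kappa/2$ then consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup is $O(e^{-\kappa\sigma/2})$ on the complementary spectral subspace. Choose $\nu\in(0,\kappa/2)$ so that no eigenvalue has real part $-\nu$. Let $\bP$ be the spectral projection for the eigenvalues with real part greater than $-\nu$. The norm is given by Lyapunov's theorem for matrices.
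\end{proof}

By density, there is a linear map $\Xi$ from $\operatorname{Ran}\bP$ to the even functions in $C_c^\infty(\R)$ with $\bP\Xi=I$. Put $M_0=C_2\sup_{|\bx|\le1}\|\Xi\bx\|_\cX+2$.

\subsection{Initial data and bootstrap hypotheses}
Let $m\ge2n+4$ be an integer, to be fixed in Proposition \ref{prop:top}. Put
$$\lambda=\frac{\nu}{4m},\qquad L=\frac{R^\delta}{\varepsilon h^3},\qquad\text{so that}\quad D=L\partial_y,\quad\frac{dy}L=\frac{ds}{R^\delta}.$$
The function $L$ is the local ratio of the length of the neck to its radius. Define
\begin{equation}\label{energy}
W=R^{\lambda-\frac12}L^{m-\frac12},\qquad Q=W\partial_y^mg,\qquad \cE=\int h\,\big(Q^2+|\partial_y^2Q|^2\big)\,dy .
\end{equation}
By \eqref{HR},
\begin{equation}\label{ints}
\int R^{2\lambda}\frac{dy}L\le C(m),\qquad\int R^{2\lambda-1}\frac{dy}L\le C(m)\,\tau^{2\lambda-1}.
\end{equation}

For $\bx_0\in\operatorname{Ran}\bP$ with $|\bx_0|\le1$, we define the initial radius by
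\begin{equation}\label{data}
\cP(h(s,0),T)=\Sigma(s)+T^{q+\nu}(\Xi\bx_0)(s/T^\delta),\qquad|s|\le2 .
\end{equation}
For small $T$ this is a smooth, even, positive function on $\mathbb S$. At $t=0$ we have $\varphi=T^\nu\Xi\bx_0$ and $|D^kw|\le C(k)T^\nu$ for all $k$. We note the recursion
\begin{equation}\label{rec}
L^{k+1}\partial_y^{k+1}=(D-kD\ln L)\,L^k\partial_y^k,\qquad D\ln L=\delta D\ln R-3Dg .
\end{equation}
Together with \eqref{DH} and \eqref{ints}, it shows that $\cE(0)\le M-2$ for some $M=M(m)$ independent of $\varepsilon$, $T$, and $\bx_0$.

Writing $\bx(t)=\tau^{-\nu}\bP\varphi$, we shall propagate the bounds
\begin{gather}
|\bx|\le1,\qquad\tau^{-\nu}\|(I-\bP)\varphi\|_\cX\le M_0,\label{B1}\\
\max_{0\le k\le m-1}\|D^kw\|_{L^\infty}\le1,\qquad\cE\le M.\label{B2}
\end{gather}
From here on, $C_0$ and $c_0$ denote positive constants independent of $m$, while $C$ may depend on $m$. None of them depends on $\varepsilon$, $T$, $t$, or $\bx_0$. We choose $m$ first, and then take $\varepsilon$ and $T$ small.

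\section{Estimates for the higher derivatives}\label{sec4}

We first show that \eqref{B2} makes the jet slender at every point, so that $E$ is small together with its derivatives. Let $\varpi=R^\lambda L^{1/2}$.

\begin{prop}\label{prop:E}
There is $C_1$, independent of $m$, such that the following holds for small $\varepsilon$. If a smooth $g$ satisfies \eqref{B2} at some time, then $Y\ge2$, $\|\theta\|_{3/2}\le c_1/2$, and $F/h\le C_1/2$. Moreover, for $0\le k\le m-1$,
\begin{equation}\label{Ak}
\|\varpi L^k\partial_y^kA\|_{3/2}\le C,\qquad\big\|\varpi L^m\big(\partial_y^mA-A'[\theta]\partial_y^m\theta\big)\big\|_{3/2}\le C,
\end{equation}
the same bounds hold for $B$, and
\begin{equation}\label{Ek}
|D^kE|\le C\varepsilon^{1/2}R^\kappa .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step I. Estimates of $\theta$.}
Since $|w|\le1$, we have $c_0R\le h\le C_0R$. Therefore $Y\ge c_0/\varepsilon$, $L\asymp\varepsilon^{-1}R^{-4\kappa}$, and
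\begin{equation}\label{varpi}
\varpi^{-1}\le C\varepsilon^{1/2}R^\kappa .
\end{equation}
By \eqref{DH}, \eqref{rec}, and \eqref{B2}, the $k$-th $y$-derivatives of $g$, $\ln R$, and $\ln L$ are $O(L^{-k})$ for $1\le k\le m-1$. In particular, all the monomials in $h,R,L$ used below are $C\varepsilon$-slow.

Integrating by parts, we get $\int h|\partial_yQ|^2dy\le C\cE$. Hence $R^{1/2}Q=\varpi L^{m-1}\partial_y^mg$ is bounded in $H^2$, and $|\partial_y^mg|+|\partial_y^{m+1}g|\le CL^{1-m}$ by the Sobolev embedding. It follows that
\begin{equation}\label{mult}
\|L^k\partial_y^kg\|_{W^{2,\infty}}\le C,\qquad1\le k\le m-1 .
\end{equation}
By \eqref{ints}, $\|\varpi/L\|_2\le C$. Combining this with \eqref{mult} and the bound for $R^{1/2}Q$, we obtain
\begin{equation}\label{thetak}
\|\varpi L^k\partial_y^k\theta\|_2\le C,\qquad0\le k\le m-1 .
\end{equation}
By \eqref{varpi}, also $\|L^k\partial_y^k\theta\|_2\le C\varepsilon^{1/2}$ for these $k$. So $A$ and $B$ are defined for small $\varepsilon$. Since $|A|,|B|\le1/2$ and $\delta<3$,
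$$0<F\le C_0\,\frac{\int R^{-3}ds}{\int R^{-4}ds}\le C_0\tau .$$
This determines $C_1$, and hence $c_1$. We decrease $\varepsilon$ so that $\|\theta\|_{3/2}\le c_1/2$.

{\bf Step II. Estimates of $A$ and $B$.}
We have $A[\theta]=\int_0^1A'[x\theta]\theta\,dx$. Since $A$ commutes with translations, the chain rule shows that for $k\ge1$ the function $\partial_y^kA[\theta]$ is a linear combination of the terms
$$A^{(i)}[\theta](\partial_y^{k_1}\theta,\dots,\partial_y^{k_i}\theta),\qquad k_1+\dots+k_i=k,\quad k_1,\dots,k_i\ge1 .$$
The only term with $i=1$ is $A'[\theta]\partial_y^k\theta$. We apply Proposition \ref{prop:AB} (ii) with the weights $\varpi L^{k_1},L^{k_2},\dots,L^{k_i}$. Then \eqref{thetak} gives \eqref{Ak}, and likewise for $B$. Finally, \eqref{Ek} follows from the embedding $H^{3/2}\subset L^\infty$, \eqref{rec}, and \eqref{varpi}.
\end{proof}

The set $\mathcal O$ is from now on defined with this $C_1$.

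\begin{prop}\label{prop:top}
If $m$ is large and $\varepsilon$ is then small, every smooth solution of \eqref{evol} satisfying \eqref{B2} obeys
$$\dot\cE\le C\tau^{2\lambda-1}.$$
\end{prop}

\begin{proof}
{\bf Step I. The equation for $Q$.}
By \eqref{mass}, $\partial_t\partial_y=\partial_y\partial_t+3\dot g\,\partial_y$. Hence
$$\partial_t\partial_y^mg=\partial_y^m\dot g+3m\,\dot g\,\partial_y^mg+3\sum_{k=1}^{m-1}\binom m{k+1}\partial_y^k\dot g\;\partial_y^{m-k}g .$$
Since $\dot L/L=\delta\dot R/R-3\dot g$, we get from \eqref{HR} that
$$h\Big(\frac{\dot W}W+3m\dot g\Big)=-V+\frac32\dot h,\qquad V:=\Big(\delta\big(m-\tfrac12\big)+\lambda-\tfrac12\Big)\Big(1+\frac{b\tau}H\Big)\frac hR .$$
The term $3m\dot g$, which has no sign, has cancelled. What remains satisfies
\begin{equation}\label{V}
V\ge c_0m,\qquad|\partial_yV|+|\partial_y^2V|\le C\varepsilon .
\end{equation}

Let $O_*(1)$ denote the sum of a function bounded by $C$ in $W^{2,\infty}$ and a function bounded by $C$ in $H^{3/2}$. This class is closed under products and acts boundedly on $H^{3/2}$. We apply the Leibniz rule to $\dot g=h^{-1}(1+A)-Fh^{-2}(1+B)$, and use \eqref{Ak} and \eqref{mult}. With $\rho=F/h$, this gives $hL^k\partial_y^k\dot g=O_*(1)$ for $k\le m-1$, and
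$$hL^m\partial_y^m\dot g=L^m\big(A'[\theta]-\rho B'[\theta]\big)\partial_y^{m+1}g+\big(2\rho(1+B)-(1+A)\big)L^m\partial_y^mg+O_*(1).$$
Collecting these formulas, we find
\begin{equation}\label{Qeq}
h\dot Q=\cN_WQ-VQ+V_1Q+Q_0,
\end{equation}
where
$$V_1=\tfrac12(1+A)+\tfrac12\rho(1+B),\qquad Q_0=R^{\lambda-\frac12}L^{-\frac12}\,O_*(1).$$
The multiplier norms of $A$, $B$, and $\rho$ on $H^{3/2}$ are at most $C_0$. Using also \eqref{ints}, we have
\begin{equation}\label{rest}
\|V_1Q\|_{3/2}\le C_0\|Q\|_2,\qquad\|Q_0\|_{3/2}\le C\tau^{\lambda-\frac12}.
\end{equation}

{\bf Step II. The energy estimate.}
By \eqref{evol} and \eqref{Ek}, $h|\dot g|+h|\partial_y\dot g|\le C_0$ for small $\varepsilon$. We also have
$$\partial_t(h\,dy)=-2\dot g\,h\,dy,\qquad\partial_t\partial_y^2Q=\partial_y^2\dot Q+6\dot g\,\partial_y^2Q+3\partial_y\dot g\,\partial_yQ .$$
Apply \eqref{hid} with $f$ replaced by $h\dot Q$, and recall that $|\theta|+|\partial_y\theta|\le C\varepsilon$. This yields
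$$\dot\cE\le2\langle Q,h\dot Q\rangle+C_0\|Q\|_2^2+C\varepsilon\|Q\|_2\|h\dot Q\|_1 .$$
By \eqref{V}, $\langle Q,VQ\rangle\ge(c_0m-C\varepsilon)\|Q\|_2^2$. The weight $W$ is $c_1$-slow for small $\varepsilon$, so Lemma \ref{lem:G} applies, with constants independent of $m$. Inserting \eqref{Qeq} and \eqref{rest} and using Young's inequality, we obtain
$$\dot\cE\le-(c_0-C\varepsilon)\|Q\|_{5/2}^2-(c_0m-C_0)\|Q\|_2^2+C\tau^{2\lambda-1}.$$
We fix $m\ge2n+4$ with $c_0m\ge C_0$, and then take $\varepsilon$ small.
\end{proof}

\section{Estimates for $(\varphi,F)$}\label{sec5}

We now treat $E$ as a given small source in the one-dimensional model.

\begin{prop}\label{prop:low}
Let $\nu_1=\nu/(2n+2)$. At any time at which an even smooth solution satisfies \eqref{B1} and \eqref{B2},
\begin{equation}\label{low}
|f|\le C\tau^\nu,\qquad\|\partial_\sigma\varphi-\bL\varphi\|_\cX\le C\tau^{\nu+\nu_1}.
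\end{equation}
If these hypotheses hold on $[0,t_1]$ and the data are given by \eqref{data}, then on $[0,t_1]$,
\begin{equation}\label{wsmall}
|w|\le C\min\{T,R\}^\nu,\qquad\max_{0\le k\le m-1}|D^kw|\le CT^\lambda .
\end{equation}
\end{prop}

\begin{proof}
{\bf Step I. The tension.}
We have $\tilde\chi\asymp\chi\asymp R/\tau$ for $|s|\le2$, and $\|\varphi\|_\cX\le C\tau^\nu$. For $|s|\le1/2$, $\cP_1(\tilde\chi)-\cP_1(\chi)=\varphi$. By \eqref{dP}, \eqref{X}, and Taylor's formula, in this region
\begin{equation}\label{taylor}
|\tilde\chi-\chi|\le C\tau^\nu\chi^{1+\kappa},\qquad\Big|J(\tilde\chi)-J(\chi)-\frac{J'(\chi)}{\cP_1'(\chi)}\varphi\Big|\le C\tau^{2\nu}\chi^{2\kappa-3}.
\end{equation}
The constraint \eqref{constraint} reads
$$f\int\tilde\chi^{-4}d\xi=\int J(\tilde\chi)\,d\xi+\int E\tilde\chi^{-3}d\xi,$$
with integrals over $|\xi|\le2\tau^{-\delta}$. Since $3-\delta=4\kappa$,
$$\int_\R\chi^{2\kappa-3}d\xi<\infty,\qquad\int_{|\xi|\ge\tau^{-\delta}/2}\chi^{\kappa-3}d\xi\le C\tau^{3\kappa}.$$
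By \eqref{Ek}, the integral containing $E$ is $O(\tau^\kappa)$. By \eqref{taylor}, $\int\tilde\chi^{-4}=\int_\R\chi^{-4}+O(\tau^\nu)$. The admissibility of $\beta$ means that $\int_\R J(\chi)=0$. As $2\nu<\kappa$, we conclude that
\begin{equation}\label{f}
|f-\Lambda(\varphi)|\le C\tau^{2\nu},\qquad|f|\le C\tau^\nu .
\end{equation}

{\bf Step II. The source term.}
By \eqref{phi}, $q^{-1}(\partial_\sigma\varphi-\bL\varphi)$ equals
$$\zeta(\tilde\chi+a+1)^{q-2}\tilde\chi E-(f-\Lambda(\varphi))(\chi+a+1)^{q-2}-f\big\{\zeta(\tilde\chi+a+1)^{q-2}-(\chi+a+1)^{q-2}\big\}.$$
We estimate each term by \eqref{X}. On $|\xi|\le1$ we have $\partial_\xi=(\chi+2)^{-\delta}D$, so $\tilde\chi$ is bounded in $C^{2n+2}[-1,1]$. By \eqref{Ek}, the first term is $O(\tau^\kappa)$ in $\cX$. By \eqref{f}, the second is $O(\tau^{2\nu})$.

Consider the expression in braces. Interpolating between \eqref{taylor} and the $C^{2n+2}$ bound shows that it is $O(\tau^{\nu_1})$ in $C^{2n+1}[-1,1]$. For $|s|\le1/2$ it is $O(\tau^\nu\chi^{q-2+\kappa})$. For $|s|\ge1/2$ it is $O(\chi^{q-2})=O(\tau^2\chi^q)$. So the third term is $O(\tau^{\nu+\nu_1})$ in $\cX$, which proves \eqref{low}.

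{\bf Step III. Estimates of $w$.}
If $|s|\le\tau^\delta$, then $|\Psi|\le C\tau^{q+\nu}$ by \eqref{X}. Otherwise, let $\tau_1=\min\{T,|s|^{1/\delta}\}\ge\tau$. At time $T-\tau_1$ we have $|\Psi(s)|\le C\tau_1^{q+\nu}$, by the previous case or by \eqref{data}. Between that time and $t$, $R(s,\cdot)\asymp|s|^{1/\delta}$. Also $|\dot\Psi|\le CR^{q-1+\nu}$, by \eqref{Psi}, \eqref{Ek}, and \eqref{f}. Hence
$$|\Psi|\le C\tau_1^{q+\nu}+C\tau_1R^{q-1+\nu}\le C\tau_1^\nu R^q .$$
Since $|w|\le C|\Psi|R^{-q}$ by \eqref{dP}, the first bound in \eqref{wsmall} follows in both cases.

By \eqref{DH}, \eqref{rec}, and \eqref{B2}, $|L^m\partial_y^mg-D^mw|\le C$. Thus $\cE\le M$ and \eqref{ints} give
$$\int R^{2\lambda}|D^mw|^2\frac{ds}{R^\delta}\le C .$$
Use the arclength of the metric $ds/R^\delta$ as a coordinate. On an arc of fixed small length, $R$ is comparable to a constant by \eqref{DH}. On such an arc, $\|w\|_{H^m}\le CR^{-\lambda}$ and $|w|\le C(TR)^{\nu/2}$. The Gagliardo--Nirenberg inequality gives
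$$\|w\|_{C^{m-1}}\le C\|w\|_{L^2}^{\frac1{2m}}\|w\|_{H^m}^{1-\frac1{2m}}\le C(TR)^{\frac\nu{4m}}R^{-\lambda}=CT^\lambda .$$
This completes the proof.
\end{proof}

\section{Proofs of the main Theorems}\label{sec6}

\subsection{Pinch-off and the shape of the neck}

\begin{proof}[Proof of Theorem \ref{thm1}]
{\bf Step I. Closing the bootstrap.}
For $|\bx_0|\le1$ and small $T$, the data \eqref{data} satisfy \eqref{B1} and \eqref{B2}. They lie in $\mathcal O$ by Proposition \ref{prop:E}. Let $t_*(\bx_0)$ be the supremum of the times $t<T$ such that the solution exists and satisfies \eqref{B1} and \eqref{B2} on $[0,t]$.

Suppose that $t_*<T$. Up to time $t_*$, $g$ is bounded in $C^{m-1}(\mathbb S)$. By Proposition \ref{prop:E} it stays in a compact subset of $\mathcal O$, so the solution continues smoothly beyond $t_*$. On $[0,t_*]$, Propositions \ref{prop:top} and \ref{prop:low} give
$$\cE\le M-2+CT^{2\lambda},\qquad\max_{k\le m-1}|D^kw|\le CT^\lambda .$$
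Duhamel's formula, Lemma \ref{lem:spec}, and \eqref{low} give
$$\tau^{-\nu}\|(I-\bP)\varphi\|_\cX\le M_0-2+CT^{\nu_1}.$$
For small $T$, these three hypotheses therefore hold strictly at $t_*$. Hence $|\bx(t_*)|=1$.

{\bf Step II. Choice of the data.}
If $\bP=0$, Step I shows that $t_*=T$. Otherwise, assume that $t_*(\bx_0)<T$ for every $\bx_0$ in the closed unit ball. At any time in $[0,t_*]$ with $|\bx|=1$, Lemma \ref{lem:spec} and \eqref{low} yield
$$\frac12\frac d{d\sigma}|\bx|^2\ge\nu_0-CT^{\nu_1}>0 .$$
Thus $t_*$ is the first time at which $|\bx|=1$, and the sphere is crossed transversally. By Proposition \ref{prop:lwp} and the strict inequalities of Step I, $t_*$ depends continuously on $\bx_0$. It vanishes when $|\bx_0|=1$. So $\bx_0\mapsto\bx(t_*)$ is a continuous retraction of the ball onto its boundary, contrary to Brouwer's theorem.

Hence $t_*=T$ for some $\bx_0$. By Section \ref{sec2}, this gives a smooth solution of \eqref{main} on $[0,T)$, and it satisfies \eqref{wsmall}.

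{\bf Step III. Return to the variable $z$.}
We have $h\asymp R$ and $\varepsilon|z|\asymp\int_0^{|s|}R^{-2}ds$. Since $\delta=2+\beta$, \eqref{HR} shows that $\tau^\beta+\varepsilon|z|\asymp R^\beta$ and $\varepsilon\ell\asymp1$. This proves (i).

For $|s|\le1$, $R$ is increasing in $|s|$, so \eqref{wsmall} gives
$$h=\tau\chi(\xi)(1+o_1),\qquad\frac{\varepsilon z}{\tau^\beta}=(1+o_2)\int_0^\xi\chi^{-2},\qquad|o_1|+|o_2|\le C\min\{T,R\}^\nu .$$
The bound $|\chi'|\le C\chi^{1-\delta}$ implies that $|x\Phi'(x)|\le C\Phi(x)$. Hence $\Phi(\varepsilon z/\tau^\beta)=\chi(\xi)(1+O(R^\nu))$. The region $|s|\le1$ contains $|\varepsilon z|\le c$, so (ii) follows. Finally, the minimum of $h$ is attained where $R\le C\tau$, and $\min H=a\tau$. This gives the formula for $\min h$.
\end{proof}

\subsection{Blow-up rates}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $t$ and $z_0$, and put $h_0=h(z_0,t)$. Dilate the part of the jet where $|z-z_0|<2h_0$ by the factor $h_0^{-1}$. By \eqref{mult}, the lateral boundary of the dilated domain is bounded in $C^4$ and close to a unit cylinder. In the proof of Proposition \ref{prop:AB}, the remainders $\tilde Z$ are bounded in $\cU$, and $F/h\le C_1$. Therefore $\bu-v(z_0,t)\be_z$ is bounded in $H^1$ and $h_0p$ is bounded in $L^2$ on the dilated domain. This pair solves the Stokes system with traction bounded in $C^2$. The local Schauder estimates for the traction problem \cite{ADN} give $h_0(|\nabla\bu|+|p|)\le C$ on the section $z=z_0$. With Theorem \ref{thm1} (i), this is the first assertion. It also shows that $|\bu-v\be_z|\le C$.

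For $|\xi|\le1$, \eqref{evol}, \eqref{Ek}, \eqref{taylor}, and \eqref{f} give
\begin{equation}\label{hdot}
\dot h=1-b/\chi(\xi)+O(\tau^\nu).
\end{equation}
At $\xi=0$ the main term is $-a$, so $\partial_zv(0,t)=-2\dot h/h=(2+O(\tau^\nu))/\tau$. Since $2\sym\nabla\bu$ is the trace-free part of $\mathbb T$, we get $\|\mathbb T\|_{L^\infty}\asymp\tau^{-1}$.

By \eqref{v}, $\varepsilon|v|\le C\int R^{-3}ds\le C\tau^{\beta-1}$. On the other hand, \eqref{hdot} gives $\dot h\le-a/2$ for $|\xi|\le\xi_0$, where $\xi_0>0$ is a small constant. Then \eqref{v} yields $\varepsilon v\ge c\tau^{\beta-1}$ at $s=\xi_0\tau^\delta$. This completes the proof.
\end{proof}

\end{document}
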